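\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, mathptmx}

\theoremstyle{plain}
\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Corollary}[Theorem]{\sc Corollary}
\newtheorem{Proposition}[Theorem]{\sc Proposition}
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
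\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\End}{\operatorname{{\mathcal E}nd}}

\begin{document}

\title{Bogomolov's inequality and the Miyaoka--Yau inequality with local terms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We refine Bogomolov's inequality for nilpotent Higgs bundles on a normal complex projective variety of dimension at least $3$ by adding a local term for every isolated singular point. In the resulting Miyaoka--Yau inequality the term of a klt point vanishes if and only if this point is a quotient singularity. So the defect in the Miyaoka--Yau inequality bounds the remaining singularities, independently of the volume.
\end{abstract}

\section*{Introduction}

Let $X$ be a complex projective manifold of dimension $n$ and let $H$ be an ample divisor such that $K_X\equiv \kappa H$ for some $\kappa\ge 0$. Consider the \emph{Miyaoka--Yau defect}
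$$\delta_H(X):=\int_X\left(c_2(X)-\frac{n}{2(n+1)}\,c_1(X)^2\right)H^{n-2}.$$
By S.-T. Yau's theorem \cite{Ya} this number is non-negative, and it is zero only for ball quotients and for \'etale quotients of abelian varieties. C. Simpson \cite{Si1} interpreted this inequality as Bogomolov's inequality for the Higgs bundle $\Omega_X\oplus\cO_X$.

On surfaces the defect also controls singular points. Y. Miyaoka proved in \cite{Mi} that a minimal surface of general type satisfies
$$c_2-\frac13c_1^2\ge \sum_x\left(\mu(x)+1-\frac1{|G_x|}\right),$$
where $x$ runs over the singular points of the canonical model, $\mu(x)$ is the Milnor number and $G_x$ is the local fundamental group.

In higher dimensions the Miyaoka--Yau inequality is known for klt varieties by \cite{GKPT1}. A. Langer \cite{La2} proved Bogomolov's inequality for logarithmic Higgs sheaves on mildly singular pairs, polarized by a collection of nef line bundles (see \cite{La3} for further inequalities on normal varieties). The Chern numbers in these results are computed on a general complete intersection surface, and such a surface misses all singularities of codimension $\ge 3$. Still, the defect knows something about these singularities. If $X$ is klt and $\delta_H(X)=0$ then $X$ has only quotient singularities: see \cite{SW}, \cite{GKP1} and \cite{LT} for $\kappa=0$, and \cite[Corollary 1.6]{GKPT2} for $\kappa>0$. These theorems give no information once $\delta_H(X)>0$.

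\medskip

The aim of this paper is to find the missing local terms for isolated singularities. To every normal isolated singularity $(X,x)$ of dimension $n\ge3$ we attach a real number $c_2(X,x)\ge 0$, which depends only on its analytic germ (see Definitions \ref{def-model} and \ref{def-c2}). The first result is an analogue of Miyaoka's inequality.

\begin{Theorem}\label{Main1}
Let $X$ be a normal complex projective variety of dimension $n\ge3$ with isolated log canonical singularities. Let $H$ be an ample $\QQ$-divisor with $K_X\equiv\kappa H$, $\kappa\ge0$, and let $\varepsilon$ be its Seshadri constant along the finite set $\Sing X$. Then
$$\delta_H(X)\ge \varepsilon^{n-2}\sum_{x\in\Sing X}c_2(X,x).$$
If $H$ is very ample and $IK_X$ is Cartier then $\varepsilon\ge \frac{1}{I(\kappa+n+1)}$.
\end{Theorem}

Ball quotients can have many quotient singularities, so these points cannot contribute. Our main theorem says that every other klt point does. It is a local counterpart of the uniformization theorems quoted above.

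\begin{Theorem}\label{Main2}
An isolated klt singularity $(X,x)$ of dimension $n\ge3$ is a quotient singularity if and only if $c_2(X,x)=0$.
\end{Theorem}

Together these theorems give a quantitative form of uniformization.

\begin{Corollary}\label{Main3}
For all $n\ge3$ and $I\ge1$ there is a constant $C(n,I)$ with the following property. Let $X$ be an $n$-dimensional projective variety with isolated klt singularities such that $IK_X$ is Cartier. Assume that either $H=K_X$ is ample, or $K_X\equiv0$ and $H$ is an ample Cartier divisor. Then
$$\sum_{x}c_2(X,x)\le C(n,I)\,\delta_H(X),$$
where the sum is taken over the non-quotient singular points, and all its terms are positive.
\end{Corollary}

Thus the number of points of a given non-quotient type is bounded linearly by the defect, no matter how large $H^n$ is. For the most common singularities the local terms can be estimated explicitly.

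\begin{Theorem}\label{Main4}
\begin{enumerate}
\item In the situation of Theorem \ref{Main1} assume that $H$ is very ample and $X$ is a local complete intersection. Then the Milnor numbers of its singular points satisfy
$$\sum_{x\in \Sing X}\mu(x)\le 2n(\kappa+n+1)^{n-2}\,\delta_H(X).$$
\item In the situation of Corollary \ref{Main3} assume that $X$ is a terminal threefold. Then it has at most $I\,C(3,I)\,\delta_H(X)$ non-quotient singular points.
\end{enumerate}
\end{Theorem}

Theorems \ref{Main1} and \ref{Main2} come from a general result on Higgs bundles. For a nilpotent Higgs bundle $(E,\theta)$ on a punctured neighbourhood of $x$ we define a number $\lambda_x(E,\theta)\ge0$. We call $E$ \emph{flat near $x$} if it admits a flat holomorphic connection on some punctured analytic neighbourhood of $x$.

\begin{Theorem}\label{Main5}
Let $X$ be a normal complex projective variety of dimension $n\ge 3$ and let $P\subset X$ be a finite set containing $\Sing X$. Let $(E,\theta)$ be a nilpotent Higgs bundle of rank $r$ on $X\backslash P$.
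\begin{enumerate}
\item If $(E,\theta)$ is slope semistable with respect to an ample $\QQ$-divisor $H$, whose Seshadri constant along $P$ is $\varepsilon$, then
$$\frac{(c_1(E)H^{n-1})^2}{2rH^n}-\int_X\ch_2(E)H^{n-2}\ge\varepsilon^{n-2}\sum_{x\in P}\lambda_x(E,\theta).$$
\item If $X$ is klt at $x\in P$ then $\lambda_x(E,\theta)=0$ if and only if $E$ is flat near $x$.
\end{enumerate}
\end{Theorem}

The inequality in (1) is sharp (see Example \ref{ex-sharp}). For a quintic threefold with $130$ nodes the left hand side in Theorem \ref{Main1} equals $50$ and the right hand side is at least $130/3$.

\medskip

The proof of (1) is short, and it depends on the use of multipolarizations. If $F$ is a divisor lying over $P$ then the surface class $(H-F)^{n-2}$ passes through the singular points, but the curve class $H(H-F)^{n-2}$ is still $H^{n-1}$. So every logarithmic extension of $E$ across $F$ is semistable, and Langer's inequality applies to it. We define $\lambda_x$ by optimizing over all extensions on all covers. This follows the pattern of the local Chern classes of J. Wahl \cite{Wa} and A. Langer \cite{La1} on normal surfaces.

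Most of the work goes into (2). We show that an optimal parabolic extension exists and that it is semistable along every exceptional divisor. The idea of reaching semistability along a divisor by elementary transformations is due to S. Langton \cite{Lan}, and X. Chen and S. Sun \cite{CS} used it on the blow-up of a smooth point. If the optimal value is zero, we construct a flat connection by lifting sections in the manner of Kawamata and Shokurov. If it is positive, we move the polarization to a Koll\'ar component, where the Campana--P\u{a}un theorem forces the Higgs field to be logarithmic.

Let us say clearly what is not proven here. We work only over $\CC$ and only with isolated singularities. We do not describe the log canonical, non-klt points with $c_2(X,x)=0$. For general klt points we prove that $c_2(X,x)$ is positive, but we give no lower bound depending only on $n$ and $I$.

\medskip

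The paper is organized as follows. Section 1 collects known facts and two lemmas. In Section 2 we define the local terms and prove the first part of Theorem \ref{Main5}. In Section 3 we construct optimal extensions, and in Section 4 we use them to prove the second part. Section 5 contains the applications to the Miyaoka--Yau inequality and some examples.

\subsection*{Notation}

All varieties are defined over $\CC$ and $n\ge3$. We often denote a $\QQ$-Cartier divisor and its pullback by the same letter. If $E$ is a vector bundle on the complement of a finite subset of $X$ then $\int_X\ch_2(E)H^{n-2}$ is computed on a general complete intersection surface. A Higgs field is \emph{nilpotent} if it is strictly triangular in some basis of the generic fibre. Semistability always means slope semistability.

\section{Preliminaries}

\subsection{Bogomolov's inequality}

\begin{Theorem}\label{Bog}
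Let $Z$ be a smooth projective variety of dimension $d\ge2$ with a simple normal crossing divisor $D$, possibly empty. Let $L_1,\dots,L_{d-1}$ be nef $\QQ$-divisors, set $\beta=L_2\cdots L_{d-1}$ and assume that $L_1^2\beta>0$. If $(\cE,\theta)$ is an $(L_1,\dots,L_{d-1})$-semistable torsion free logarithmic Higgs sheaf of rank $r$ on $(Z,D)$ then
$$2r\ch_2(\cE)\beta\le c_1(\cE)^2\beta\le\frac{(c_1(\cE)L_1\beta)^2}{L_1^2\beta}.$$
\end{Theorem}

For reflexive sheaves the first inequality is proven in \cite[Subsection 7.2]{La2}, and passing to the reflexive hull does not decrease $\ch_2(\cE)\beta$. The second inequality is the Hodge index theorem.

We will also use the standard fact that Harder--Narasimhan filtrations of (Higgs) sheaves are compatible with generically finite pullbacks, if the polarization is pulled back as well. Tensor products of semistable sheaves are semistable modulo torsion, for any movable curve class (see \cite{GKP2}).

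\subsection{Numerically flat bundles}

A vector bundle is \emph{numerically flat} if it is nef and has a nef dual. The next theorem is the case $\theta=0$ of \cite[Theorem 2 and Corollary 3.10]{Si2}, together with the functoriality of Simpson's correspondence.

\begin{Theorem}\label{Simpson}
Let $A$ be an ample divisor on a smooth projective variety of dimension $d\ge 2$. A reflexive $A$-semistable sheaf $\cE$ with $c_1(\cE)A^{d-1}=\ch_2(\cE)A^{d-2}=0$ is locally free and numerically flat. Every numerically flat bundle on a smooth projective variety carries a canonical flat connection, compatible with morphisms of bundles and with pullbacks.
\end{Theorem}

\begin{Lemma}\label{locally-free}
Let $\cE$ be a reflexive sheaf on a smooth variety of dimension $n$ and let $T$ be a smooth projective prime divisor with an ample divisor $A$. Assume that $\cE|_T$ is $A$-semistable of degree $0$ and $\ch_2(\cE|_T)A^{n-3}=0$. Then $\cE$ is locally free along $T$ and $\cE|_T$ is numerically flat.
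\end{Lemma}

\begin{proof}
The sheaf $\cE|_T$ is torsion free. Let $\cG$ be its reflexive hull and let $\cQ=\cG/(\cE|_T)$. By Theorem \ref{Bog} we have $\ch_2(\cG)A^{n-3}\le0$. So this number is zero and $\cQ$ is supported in codimension $\ge3$ in $T$. By Theorem \ref{Simpson}, $\cG$ is a numerically flat bundle.

Suppose that $\cQ\ne0$. Let $y$ be a generic point of its support and let $t$ be an equation of $T$ at $y$. In the local ring of $y$ we have $H^1_y(\cE|_T)=\cQ_y$ and $H^2_y(\cE|_T)=0$. Hence $t$ acts surjectively on $H^2_y(\cE)$. This module has finite length because $\cE$ is reflexive, so it vanishes. Since also $H^1_y(\cE)=0$, we get $\cQ_y=0$, a contradiction. So $\cE|_T=\cG$, and $\cE$ is locally free along $T$ by Nakayama's lemma.
\end{proof}

\begin{Lemma}\label{local-system}
Let $D$ be a projective simple normal crossing divisor and let $\cE$ be a vector bundle on $D$, numerically flat on each component. Then there is a local system $\LL\subset\cE$ with $\LL\otimes\cO_D=\cE$, which is preserved by all automorphisms of the pair $(D,\cE)$.
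\end{Lemma}

\begin{proof}
Take $y\in D$ and a vector in the fibre of $\cE$ at $y$. On each branch of $D$ at $y$ it extends to a germ of a section, horizontal for the canonical connection. By compatibility with pullbacks these germs agree on the intersections of branches. So they glue to a germ of a section on $D$. Such germs form $\LL$.
\end{proof}

\subsection{Koll\'ar components}\label{Kollar}

Let $x$ be a klt point of a projective variety $X$ such that $X\backslash\{x\}$ is smooth. By \cite[Lemma 1]{Xu} there is a projective birational morphism $Y_0\to X$, which is an isomorphism over $X\backslash\{x\}$, such that the reduced fibre over $x$ is a prime divisor $S$, the pair $(Y_0,S)$ is plt and $-S$ is $\QQ$-Cartier and relatively ample. If we write $(K_{Y_0}+S)|_S=K_S+\Delta_S$ then $(S,\Delta_S)$ is klt and $-(K_S+\Delta_S)$ is ample.

By the classification of plt surface pairs there is an open subset $Y_0^\circ\subset Y_0$, with complement of codimension $\ge3$, on which $(Y_0,S)$ is locally a quotient of a pair $(V,S_V)$ of smooth varieties by a cyclic group acting freely in codimension $1$. The bundles $\Omega_V(\log S_V)$ define an orbifold vector bundle $\cL$ on $Y_0^\circ$.

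\begin{Lemma}\label{negative}
On any generically finite cover of $S$, all subsheaves of the pullback of $\cL|_S$ have non-positive degree with respect to the pullback of $-S|_S$.
\end{Lemma}

\begin{proof}
The residue sequence presents $\cL|_S$ as an extension of $\cO$ by the orbifold cotangent sheaf $\Omega(S,\Delta_S)$. Choose a general effective $\Delta'\sim_\QQ-(K_S+\Delta_S)$ such that $(S,\Delta_S+\Delta')$ is klt. Then $\Omega(S,\Delta_S)\subset\Omega(S,\Delta_S+\Delta')$ and the second sheaf has degree $0$. By \cite[Theorem 2.1]{CP}, all quotients of the orbifold cotangent sheaf of a log canonical pair with pseudo-effective log canonical divisor have non-negative degree. So $\Omega(S,\Delta_S+\Delta')$ is semistable, and it remains so on every cover.
\end{proof}

The algebraic local fundamental group of a klt point is finite by \cite[Theorem 1]{Xu}. Since finitely generated linear groups are residually finite, every local system on a small punctured neighbourhood of $x$ has finite monodromy.

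\section{Bogomolov's inequality with local terms}

\subsection{Models}

Let $x$ be a point of a normal $n$-dimensional variety $X$, which is smooth on a punctured neighbourhood of $x$. Let $X^h$ be the spectrum of the henselization of $\cO_{X,x}$ and let $\fm$ be its maximal ideal. We fix a nilpotent Higgs bundle $(E,\theta)$ on $X^h\backslash\{x\}$.

\begin{Definition}\label{def-model}
A \emph{model} of $(E,\theta)$ at $x$ consists of
\begin{enumerate}
\item a projective, surjective, generically finite morphism $f:Z\to X^h$, where $Z$ is regular and connected and $D=f^{-1}(x)_{\rm red}$ is a simple normal crossing divisor,
\item a vector bundle $\cE$ on $Z$ extending $f^*E$, such that the pullback of $\theta$ extends to $\cE\to\cE\otimes\Omega_Z(\log D)$,
\item a $\QQ$-divisor $F$ supported on $D$, such that $-F$ is nef on $D$.
\end{enumerate}
Its \emph{value} is the number
$$\frac1{\deg f}\,\ch_2(\cE)(-F)^{n-2},$$
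which is computed on the projective components of $F$. For an $\fm$-primary ideal $\fa$ we set $F_\fa=\sum\ord_T(\fa)\,T$, where $T$ runs over the components of $D$. We define $\lambda_x(E,\theta;\fa)$ as the supremum of the values of models with $F\le F_\fa$, and we set $\lambda_x(E,\theta)=\lambda_x(E,\theta;\fm)$.
\end{Definition}

Pulling a model back along $Z'\to Z$ changes neither its value nor the condition $F\le F_\fa$.

\begin{Remark}\label{existence}
At the generic point of any divisor there is a lattice on which $\theta$ has no pole. Indeed, it suffices to multiply the vectors of a triangular basis by suitable powers of a uniformizer. Such lattices define a reflexive logarithmic extension of $E$ on a log resolution. After a further resolution with centres over its non-locally free locus, its pullback modulo torsion is a logarithmic Higgs bundle. So models exist, and taking $F=0$ we see that $\lambda_x(E,\theta;\fa)\ge0$.
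\end{Remark}

\subsection{The inequality}

Let $X$ be normal and projective, let $P\supset\Sing X$ be a finite set and let $\fa$ be an ideal sheaf with cosupport $P$. The \emph{Seshadri constant} $\varepsilon(H,\fa)$ of an ample $\QQ$-divisor $H$ is the largest $t$ for which $H-tF_\fa$ is nef on the normalized blow-up of $\fa$. The first part of Theorem \ref{Main5} is the case of reduced $\fa$ in the following result.

\begin{Theorem}\label{inequality}
Let $(E,\theta)$ be an $H$-semistable nilpotent Higgs bundle of rank $r$ on $X\backslash P$. Then
$$\frac{(c_1(E)H^{n-1})^2}{2rH^n}-\int_X\ch_2(E)H^{n-2}\ge\varepsilon(H,\fa)^{n-2}\sum_{x\in P}\lambda_x(E,\theta;\fa).$$
\end{Theorem}

\begin{proof}
For each $x\in P$ take a model $(Z_x,\cE_x,F_x)$ with $F_x\le F_\fa$ and call its value $q_x$. These models are defined over \'etale neighbourhoods. Choose a finite Galois extension of $\CC(X)$ containing the function fields of all the corresponding varieties. By flattening and resolution of singularities it is the function field of a smooth projective variety $f:Z\to X$ with the following properties: $D=f^{-1}(P)_{\rm red}$ is a simple normal crossing divisor, $\fa\cO_Z$ is invertible, and for $x\in P$ every connected component of $Z\times_XX^h$ admits an $X^h$-morphism onto $Z_x$. Gluing $f^*E$ with the pullbacks of the models, we obtain a logarithmic Higgs bundle $\cE$ on $(Z,D)$ and a $\QQ$-divisor $F\le F_\fa$ such that
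$$\ch_2(\cE)(-F)^{n-2}=\deg f\cdot\sum q_x.$$

Take a rational $0<t\le\varepsilon(H,\fa)$ and set $L=H-tF$. If a curve $C$ lies in $D$ then $LC=-tFC\ge0$. Otherwise $LC\ge(H-tF_\fa)C\ge0$. So $L$ is nef. Since $D$ lies over a finite set, we have $HF=0$ and hence
\begin{equation}\label{products}
L^{n-2}=H^{n-2}+t^{n-2}(-F)^{n-2},\qquad HL^{n-2}=H^{n-1}.
\end{equation}
The second equality shows that $\cE$ is an $(H,L,\dots,L)$-semistable logarithmic Higgs bundle. So Theorem \ref{Bog} gives
$$\frac{\ch_2(\cE)L^{n-2}}{\deg f}\le \frac{(c_1(E)H^{n-1})^2}{2rH^n}.$$
By (\ref{products}) the left hand side is $\int_X\ch_2(E)H^{n-2}+t^{n-2}\sum q_x$. Now take the supremum over $t$ and over the models.
\end{proof}

Without semistability we can apply Theorem \ref{Bog} to the Harder--Narasimhan factors of the underlying bundle. If those of $E$ have ranks $r_i$ and degrees $d_i$, we get
\begin{equation}\label{unstable}
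\frac{\ch_2(\cE)L^{n-2}}{\deg f}\le\sum_i\frac{d_i^2}{2r_iH^n}.
\end{equation}
Any local situation can be compactified so that $P=\{x\}$ and $E$ is a vector bundle on $X\backslash P$. So (\ref{unstable}) shows that $\lambda_x(E,\theta;\fa)$ is always finite.

\begin{Lemma}\label{trivial}
Every model of the trivial bundle of rank $r$ satisfies
$$2r\ch_2(\cE)(-F)^{n-2}\le c_1(\cE)^2(-F)^{n-2}\le0.$$
\end{Lemma}

\begin{proof}
Repeat the above construction with $P=\{x\}$, $E=\cO^{\oplus r}$, $\theta=0$ and small $t$, and use both inequalities of Theorem \ref{Bog}.
\end{proof}

\section{Optimal parabolic extensions}\label{optimal}

In this section $X$ is normal and projective, $X\backslash\{x\}$ is smooth and $E$ is a vector bundle of rank $r$ on $X\backslash\{x\}$. No Higgs field is involved. Let $\pi:Y\to X$ be a projective log resolution, which is an isomorphism over $X\backslash\{x\}$, and let $D=\sum D_i$ be the reduced fibre over $x$.

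We fix divisors $F_1,\dots,F_{n-2}$ supported on $D$ and a very ample divisor $H$ on $X$, such that all $L_j=H-F_j$ are base point free. Set
$$\gamma=(-F_1)\cdots(-F_{n-2})=L_1\cdots L_{n-2}-H^{n-2}.$$
By $\Sigma\subset Y$ we denote an intersection of general members of the systems $|L_j|$. It is a smooth surface, transversal to the strata of $D$ and disjoint from any given subset of codimension $\ge3$.

\subsection{Existence}

A \emph{parabolic extension} $w$ of $E$ assigns to each $D_i$ a function on the generic fibre of $E$ of the form
$$w_i\Big(\sum_k a_ke_k\Big)=\min_k\,(\ord_{D_i}a_k+\alpha_k),$$
where $e_1,\dots,e_r$ is a basis and $\alpha_k\in\QQ$ (both depend on $i$). Let $N$ be a common denominator of all $\alpha_k$. By Kawamata's covering lemma \cite[Theorem 1-1-1]{KMM} there is a finite Galois cover $g:\tilde Y\to Y$ with group $G$, such that $\tilde Y$ is smooth, $g^*D_i=N\tilde D_i$ with $\tilde D_i$ smooth, and $\tilde D=\sum\tilde D_i$ has simple normal crossings.

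Let $\cE_w$ be the reflexive sheaf on $\tilde Y$ that is the pullback of $E$ outside $\tilde D$, and that is generated by $z^{-N\alpha_k}e_k$ at each generic point of $\tilde D_i$, where $z$ is a uniformizer. It is $G$-equivariant. This is the usual correspondence between parabolic and equivariant sheaves (see \cite{Bi}). We set
$$q(w)=\frac1{|G|}\ch_2(\cE_w)\gamma.$$

To compute this number, let $\cE_0$ be the reflexive sheaf on $Y$ defined by the conditions $w_i\ge0$. Then $w_i$ amounts to a flag of saturated subsheaves in $\cE_0|_{D_i}$, with graded pieces $\Gr_{ik}$ of ranks $r_{ik}$, and to weights
\begin{equation}\label{polytope}
1\ge\alpha_{i1}\ge\alpha_{i2}\ge\dots\ge0.
\end{equation}
Conversely, for fixed $\cE_0$ and flags, every rational point of the polytope (\ref{polytope}) defines a parabolic extension. Near a point $y\in D_i\cap D_j\cap\Sigma$ the bundle $\cE_0|_\Sigma$ has a frame adapted to both flags. Let $r_{y,kl}$ be the number of its vectors of type $(k,l)$. Then
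\begin{equation}\label{formula}
\begin{split}
q(w)=\ch_2(\cE_0)\gamma&+\sum_{i,k}\alpha_{ik}\deg(\Gr_{ik}|_{D_i\cap\Sigma})+\frac12\sum_{i,k}\alpha_{ik}^2r_{ik}\,D_i^2\Sigma\\
&+\sum_{i<j}\ \sum_{y\in D_i\cap D_j\cap\Sigma}\ \sum_{k,l}\alpha_{ik}\alpha_{jl}\,r_{y,kl}.
\end{split}
\end{equation}
This is the standard formula for the parabolic $\ch_2$ (see \cite[Section 3.1]{Mo}). To obtain it on the whole closed polytope, raise the weights from $0$ in steps of $1/N$. On the preimage of $\Sigma$ each step is an elementary transformation, and raising $\alpha_{ik}$ adds
$$\frac1N\Big(\deg(\Gr_{ik}|_{D_i\cap\Sigma})+r_{ik}\big(\alpha_{ik}+\tfrac1{2N}\big)D_i^2\Sigma+\sum_{j\ne i}\sum_{y,l}r_{y,kl}\,\alpha_{jl}\Big)$$
to $q$. In particular, $q(w)$ does not depend on the cover.

\begin{Proposition}\label{maximum}
The function $q$ attains its maximum on the set of parabolic extensions.
\end{Proposition}

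\begin{proof}
We have $HL_1\cdots L_{n-2}=H^{n-1}$. So the proof of (\ref{unstable}), with $L^{n-2}$ replaced by $L_1\cdots L_{n-2}$, shows that $q$ is bounded from above.

Fix $\cE_0$ and the flags. By (\ref{formula}), $2q$ is a polynomial of degree $\le2$ in the weights, with integer coefficients. Its quadratic part and the polytope (\ref{polytope}) belong to a finite set, which depends only on $r$ and on the intersection numbers $D_iD_j\Sigma$.

Among the points of the polytope where this polynomial is largest, choose one lying on a face of minimal dimension. It is a critical point of the restriction to the affine span of this face. The Hessian of the restriction is non-degenerate, since otherwise the polynomial would be constant on a line through our point and we could move to a smaller face. By Cramer's rule the point is rational, with denominators bounded in terms of the above finite set.

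So there is an integer $N_0$, independent of $\cE_0$ and the flags, such that the maximum of $q$ on each polytope is attained at a parabolic extension and lies in $\frac1{N_0}\ZZ$. A subset of $\frac1{N_0}\ZZ$ that is bounded from above has a largest element.
\end{proof}

A parabolic extension at which $q$ is maximal will be called \emph{optimal} for $(F_1,\dots,F_{n-2})$.

\subsection{Semistability along the exceptional divisors}

\begin{Proposition}\label{semistable}
Let $w$ be optimal and let $T$ be an irreducible component of $\tilde D$. Then $\cE_w|_T$ is $(-F_1,\dots,-F_{n-2})$-semistable of degree $0$. If $-F_1$ is $\pi$-ample then
$$\ch_2(\cE_w|_T)(-F_2)\cdots(-F_{n-2})\le0.$$
\end{Proposition}

\begin{proof}
Let $T\subset\tilde D_i$ and suppose that $\cE_w|_T$ has a subsheaf of positive degree. Let $\cG\subset\cE_w|_{\tilde D_i}$ be the part of the Harder--Narasimhan filtration with positive slopes, taken on every component of $\tilde D_i$, and let $s$ be its rank. This subsheaf is $G$-invariant. So it is a sum of eigensheaves of the inertia group, and these descend to subsheaves of the $\Gr_{ik}$. Therefore the basis defining $w_i$ can be chosen so that $\cG$ is generically spanned by the images of $z^{-N\alpha_k}e_k$ with $k\le s$.

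For small rational $t>0$ let $w(t)$ be obtained by adding $t/N$ to $\alpha_1,\dots,\alpha_s$. Viewed on $\tilde Y$, this is the parabolic structure on $\cE_w$ along $\tilde D_i$ with flag $\cG$ and weights $(t,0)$. The two descriptions give vector bundles on finite covers of $\Sigma$. On a common normal finite cover they agree in codimension $1$, so they are equal. We can therefore use (\ref{formula}) on $\tilde Y$, and we get
$$|G|\,\big(q(w(t))-q(w)\big)=t\deg\cG+O(t^2).$$
This contradicts optimality. Similarly, if there is a quotient of negative degree, let $\cQ$ be the quotient given by the negative Harder--Narasimhan slopes. Lowering the weights of the corresponding basis vectors by $t/N$ changes $|G|\,q$ by $-t\deg\cQ+O(t^2)$, again a contradiction. This proves the first assertion.

Now let $-F_1$ be $\pi$-ample and let $\beta=(-F_2)\cdots(-F_{n-2})$, restricted to $T$. If $F_1^2\beta>0$ then the second assertion follows from Theorem \ref{Bog}. Otherwise $\beta=0$, because it is represented by an effective cycle.
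\end{proof}

\section{Local terms at klt points}

Here we prove the second part of Theorem \ref{Main5}. We keep the notation of Section \ref{optimal} and we assume that $X$ is klt at $x$. We take $Y$ to be a log resolution of the pair $(Y_0,S)$ from Subsection \ref{Kollar}, obtained by blowing up centres over $S$. Then there is a divisor $F=\sum b_iD_i$, $b_i>0$, such that $-F$ is $\pi$-very ample. Let $F'$ be the pullback of a sufficiently large and divisible multiple of $S$. Then $F\le F'$, and we can assume that $H-F'$ is the pullback of a very ample divisor on $Y_0$.

For $0\le j\le n-2$ let $q_j$ be the maximum of $q$ for the collection consisting of $n-2-j$ copies of $F$ followed by $j$ copies of $F'$.

\begin{Lemma}\label{monotone}
We have $0\le q_0\le q_1\le\dots\le q_{n-2}$.
\end{Lemma}

\begin{proof}
Let $j<n-2$, let $w$ be optimal for the $j$-th collection and set $\beta=(-F)^{n-3-j}(-F')^j$. By Proposition \ref{semistable} we have $\ch_2(\cE_w)R\beta\le0$ for every effective divisor $R$ supported on $\tilde D$. Taking $R=F$ and $R=F'-F$ we get
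$$0\le|G|\,q_j=-\ch_2(\cE_w)F\beta\le-\ch_2(\cE_w)F'\beta\le|G|\,q_{j+1}.$$
\end{proof}

\subsection{Construction of a flat connection}

\begin{Proposition}\label{flat}
If $q_0=0$ then $E$ is flat near $x$.
\end{Proposition}

\begin{proof}
Let $w$ be optimal for $(F,\dots,F)$. Write $\cE=\cE_w$ and $f=\pi\circ g$. The number $-q_0$ is a combination with positive coefficients of the numbers $\ch_2(\cE|_T)(-F)^{n-3}$, where $T$ runs over the components of $\tilde D$. By Proposition \ref{semistable} these numbers are $\le0$, so they all vanish. By Lemma \ref{locally-free}, $\cE$ is locally free and it is numerically flat on each $T$.

Lemma \ref{local-system} gives a $G$-equivariant local system $\LL$ on $\tilde D$ with $\LL\otimes\cO_{\tilde D}=\cE|_{\tilde D}$. It extends, together with the $G$-action, to $f^{-1}(B)$ for a small Stein neighbourhood $B$ of $x$. We shrink $B$ whenever necessary. Set $\cH=\LL^\vee\otimes\cE$. This bundle is numerically flat on each $T$, and the above equality is a $G$-invariant section $\varphi$ of $\cH|_{\tilde D}$. We will extend $\varphi$ from a part of $\tilde D$ to $f^{-1}(B)$.

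Let $a_i>0$ be the log discrepancy of $D_i$ over $X$ and let $c=\min a_i/b_i$. Let $D'$ be the sum of those $\tilde D_i$ for which $a_i=cb_i$. The $\QQ$-divisor $A=-f^*K_X-cF$ is $f$-ample and its fractional part is supported on $\tilde D$. The coefficient of $\tilde D_i$ in $K_{\tilde Y}+A$ is $N(a_i-cb_i)-1$. Hence
$$K_{\tilde Y}+\lceil A\rceil=Q-D',$$
where $Q$ is effective, $G$-invariant and has no common component with $D'$. Outside $\tilde D$ the divisor $Q$ is the ramification divisor of $g$.

Let $\rho$ be the rank of $\cH$ and let $\xi$ be the tautological class on $\PP(\cH)$. The class $(\rho+1)\xi+A-\det\cH$ is ample on the fibre over $x$, and hence over $B$. Adding $K_{\PP(\cH)}$ to its round-up gives $\xi+K_{\tilde Y}+\lceil A\rceil$. So the Kawamata--Viehweg vanishing theorem for projective morphisms of complex spaces (see \cite[Section 3]{Na}) yields
$$H^1(f^{-1}(B),\cH(Q-D'))=0.$$
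Therefore $\varphi|_{D'}$ lifts to a section $\psi$ of $\cH(Q)$. After averaging we can assume that $\psi$ is $G$-invariant.

We claim that $\psi$ has no poles. First consider a component $R_0\not\subset\tilde D$ of the ramification divisor, with ramification index $e$. Its inertia group acts trivially on $\cE|_{R_0}$, because $\cE$ is a pullback outside $\tilde D$. Since $R_0$ meets $\tilde D$, this group also acts trivially on $\LL|_{R_0}$, and so on $\cH|_{R_0}$. Hence the order of pole of the invariant section $\psi$ along $R_0$ is divisible by $e$. It is at most $e-1$, so it is zero.

Thus the polar divisor $R$ of $\psi$ is supported on $\tilde D$. The intersection form of the components of $\tilde D$ on the preimage of $\Sigma$ is negative definite. So if $R\ne0$ then some component $T$ of $R$ satisfies $RT(-F)^{n-2}<0$. But $\psi$ gives a non-zero map $\cO_T(-R)\to\cH|_T$, and $\cH|_T$ is semistable of degree $0$. This proves the claim.

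On each component of $\tilde D$ the determinant of $\psi:\LL\otimes\cO\to\cE$ is a section of a numerically trivial line bundle. So it vanishes either identically or nowhere. It is non-zero on $D'$, and $D'$ meets every connected component of $\tilde D$, as $D$ is connected. Therefore $\psi$ is an isomorphism on $f^{-1}(B)$.

Finally, the stabilizer of a point of $f^{-1}(B\backslash\{x\})$ acts trivially on the fibre of $f^*E$, and hence on the stalk of $\psi(\LL)$. So $\psi(\LL)$ descends to a local system on $B\backslash\{x\}$, whose associated vector bundle is $E$.
\end{proof}

\subsection{Poles of the Higgs field}

\begin{Proposition}\label{logarithmic}
Let $\theta$ be a nilpotent Higgs field on $E$, defined on a punctured neighbourhood of $x$. Then $(E,\theta)$ has a model at $x$ with divisor $F'$ and value $q_{n-2}$.
\end{Proposition}

\begin{proof}
Let $w$ be optimal for $(F',\dots,F')$. Remove from $Y_0^\circ$ the centres of those $D_i$ whose centre has codimension $\ge3$, and let $\tilde Y^\circ$ be the preimage of the resulting open set. The surface $\Sigma$ now comes from a general complete intersection of very ample divisors on $Y_0$. So its preimage $\tilde\Sigma$ lies in $\tilde Y^\circ$, and it meets in a curve every component of $\tilde D$ that meets $\tilde Y^\circ$. Let us call these components \emph{visible}.

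We can take $N$ divisible by the orders of the local groups of $Y_0^\circ$. The charts $V\to Y_0$ are \'etale outside $S$. So by Abhyankar's lemma the map $\tilde Y^\circ\to Y_0$ lifts locally to these charts. Hence $\cL$ pulls back to a vector bundle
$$\tilde\cL\subset\Omega_{\tilde Y^\circ}(\log\tilde D).$$
If $T$ is visible then all subsheaves of $\tilde\cL|_{T\cap\tilde Y^\circ}$ have degree $\le0$ on the general curve $T\cap\tilde\Sigma$. If $T$ dominates $S$, this is Lemma \ref{negative}. Otherwise the components of $T\cap\tilde\Sigma$ are contracted in $Y_0$, so $\tilde\cL$ becomes trivial on their \'etale covers.

Assume that $\theta\ne0$ and view it as a rational map $\End\cE_w\dashrightarrow\tilde\cL$. Let $R$ be the smallest divisor supported on the visible components, such that $\theta$ maps $\End\cE_w$ into $\tilde\cL(R)$ along these components. Suppose that the positive part $R^+$ of $R$ is non-zero. By negative definiteness we have
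$$RR^+\tilde\Sigma\le(R^+)^2\tilde\Sigma<0,$$
so $RT\tilde\Sigma<0$ for some component $T$ of $R^+$. By minimality of $R$ the map
$$\End\cE_w|_T\to\tilde\cL(R)|_T$$
is non-zero at the generic point of $T$. Its source is semistable of degree $0$ by Proposition \ref{semistable} and the tensor product theorem. So its image has degree $\ge0$ on $T\cap\tilde\Sigma$. But all non-zero subsheaves of the target have negative degree. This contradiction shows that $R\le0$. Thus $\theta$ is logarithmic on $\cE_w$ along all visible components, which is also clear if $\theta=0$.

Along the remaining components we replace the lattices of $\cE_w$ by lattices on which $\theta$ has no pole. Then we make the resulting reflexive sheaf locally free, as in Remark \ref{existence}. Both operations take place over $x$ and away from a general $\tilde\Sigma$. So they change neither $\ch_2\cdot H^{n-2}$ nor $\ch_2\cdot(H-F')^{n-2}$, and the value of the resulting model is $q(w)=q_{n-2}$.
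\end{proof}

\begin{proof}[Proof of Theorem \ref{Main5}, (2)]
The assertion is local. After blowing up away from $x$ we can assume that $X\backslash\{x\}$ is smooth and $E$ extends to a vector bundle on it.

If $E$ is not flat near $x$ then $q_{n-2}\ge q_0>0$ by Lemma \ref{monotone} and Proposition \ref{flat}. For small rational $t>0$ we have $tF'\le F_\fm$. So Proposition \ref{logarithmic} gives $\lambda_x(E,\theta)\ge t^{n-2}q_{n-2}>0$.

If $E$ is flat near $x$ then its monodromy is finite (see Subsection \ref{Kollar}). So the reflexive pullback of $E$ to some finite normal cover of $X^h$ is free. Any model can be pulled back so that it dominates this cover. By Lemma \ref{trivial} its value is $\le0$.
\end{proof}

\section{The Miyaoka--Yau inequality with local terms}

\subsection{The general case}

On the smooth locus $U$ of $X$ we consider Simpson's Higgs bundle $E_X=\Omega_U\oplus\cO_U$. Its Higgs field $\theta_X$ is the identity map $\Omega_U\to\cO_U\otimes\Omega_U$ on the first summand and zero on the second one.

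\begin{Definition}\label{def-c2}
For a normal isolated singularity $(X,x)$ of dimension $n\ge3$ we set $c_2(X,x)=\lambda_x(E_X,\theta_X)$.
\end{Definition}

This number depends only on the henselization. By Artin's approximation theorem it depends only on the analytic germ.

\begin{proof}[Proof of Theorem \ref{Main1}]
The sheaf $\Omega_U$ is $H$-semistable, by \cite[Theorem A]{Gu} if $\kappa>0$ and by \cite[Theorem 2.1]{CP} if $\kappa=0$. Its slope $\nu$ is non-negative. A non-zero saturated Higgs subsheaf of $E_X$ contains $\cO_U$. So it has the form $\cG\oplus\cO_U$ with $\cG\subset\Omega_U$ of some rank $s$, and its slope is at most $\frac{s}{s+1}\nu\le\frac n{n+1}\nu$. Hence $(E_X,\theta_X)$ is semistable. Since $K_X\equiv\kappa H$, the left hand side in Theorem \ref{inequality} equals $\delta_H(X)$. This proves the inequality.

Now assume that $H$ is very ample and $IK_X$ is Cartier. The image of $(\Omega^n_X)^{\otimes I}\to\cO_X(IK_X)$ has the form $J\cdot\cO_X(IK_X)$ for an ideal sheaf $J$. If $J$ is trivial at a point then $\Omega^n_X/{\rm Torsion}$ is invertible there. In this case the Nash blow-up is an isomorphism, and the point is smooth by Nobile's theorem \cite{No}. So the cosupport of $J$ is $\Sing X$.

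The sheaf $\Omega_X^n((n+1)H)$ is globally generated, being a quotient of the corresponding sheaf on the ambient projective space. Therefore $I(\kappa+n+1)H-F_J$ is nef. We have $F_\fm\le F_J$ at each singular point. So the nefness argument from the proof of Theorem \ref{inequality} gives
\begin{equation}\label{Seshadri}
\varepsilon\ge\varepsilon(H,J)\ge\frac1{I(\kappa+n+1)}.
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
At an isolated quotient singularity $\Omega_U$ is flat near $x$, so $c_2(X,x)=0$ by Theorem \ref{Main5}. Conversely, if $c_2(X,x)=0$ then $E_X$ is flat near $x$, with finite monodromy. So it becomes trivial on a finite Galois cover $(X_1,x_1)\to(X,x)$, \'etale outside $x_1$. The germ $X_1$ is klt, and its tangent sheaf is free, being a direct summand of a free module. A klt variety with locally free tangent sheaf is smooth by \cite[Theorem 6.1]{GKKP}.
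\end{proof}

\begin{proof}[Proof of Corollary \ref{Main3}]
By Koll\'ar's effective base point freeness \cite{Ko}, $mH$ is very ample for some $m$ depending only on $n$ and $I$. We have $K_X\equiv\kappa\, mH$ with $0\le\kappa\le1$ and $\delta_{mH}(X)=m^{n-2}\delta_H(X)$. So by Theorem \ref{Main1} we can take $C(n,I)=(mI(n+2))^{n-2}$. Positivity of the terms is Theorem \ref{Main2}.
\end{proof}

\subsection{Complete intersections}

\begin{Proposition}\label{lci}
Let $(X,x)$ be an isolated complete intersection singularity of embedding dimension $n+c$, $c\ge1$, and let $J$ be its Jacobian ideal. Then
$$\lambda_x(E_X,\theta_X;J)\ge\frac{e(J)}{2c}\ge\frac{\mu(x)}{2c}\qquad\hbox{and}\qquad c_2(X,x)\ge\frac{c\cdot e(\fm)}2\ge1,$$
where $e$ denotes the Hilbert--Samuel multiplicity.
\end{Proposition}

\begin{proof}
Near $x$ we have the conormal sequence $0\to\cO_X^{\oplus c}\to\cO_X^{\oplus n+c}\to\Omega_X\to0$, and $J$ is generated by the maximal minors of the first map. Let $f:Z\to X^h$ be a log resolution of $J$ and $\fm$. The saturation $\cN$ of $\cO_Z^{\oplus c}$ in $\cO_Z^{\oplus n+c}$ is a subbundle with $c_1(\cN)=F_J$. The quotient $\cW=f^*\Omega_X/{\rm Torsion}$ maps to $\Omega_Z$. So $\cW\oplus\cO_Z$, together with $F=F_J$ or $F=F_\fm$, is a model of $(E_X,\theta_X)$. On the other hand, $\cN$ is a model of the trivial bundle. Lemma \ref{trivial} gives
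$$\ch_2(\cW)(-F)^{n-2}=-\ch_2(\cN)(-F)^{n-2}\ge-\frac1{2c}F_J^2(-F)^{n-2}.$$
For $F=F_J$ the right hand side is $e(J)/2c$. For $F=F_\fm$ it is $\frac1{2c}$ times the mixed multiplicity of $(J,J,\fm,\dots,\fm)$. This multiplicity is at least $c^2e(\fm)$, because $J\subset\fm^c$.

It remains to show that $\mu(x)\le e(J)$. Let $J'\subset J$ be generated by the maximal minors of the derivatives along a general hyperplane. By the L\^e--Greuel formula (see \cite[Chapter 5]{Lo}) the colength of $J'$ is the sum of $\mu(x)$ and the Milnor number of the hyperplane section. The exceptional fibre has dimension $n-1$, so $n+c-1$ general sections generate $\cN^*$ along it. Hence $J'\cO_Z=J\cO_Z$ and $e(J')=e(J)$. In a Cohen--Macaulay ring the colength of an $\fm$-primary ideal does not exceed its multiplicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main4}]
In (1) we can take $I=1$, and the ideal $J$ in (\ref{Seshadri}) is the Jacobian ideal. By inversion of adjunction \cite{EM}, the pair formed by the ambient smooth $(n+c)$-fold and the $c$-th power of the ideal of $X$ is log canonical. Blowing up the origin gives $n+c-2c\ge0$, so $c\le n$. Now apply Theorem \ref{inequality} with $\fa=J$ and use Proposition \ref{lci}.

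For (2) let $(X_1,x_1)$ be the index one cover of a non-quotient terminal point $(X,x)$. Its degree divides $I$, it is \'etale outside $x_1$, and $X_1$ is an isolated hypersurface singularity (see \cite{Re}). Every model at $x_1$ is also a model at $x$, and the pullback of $\fm$ is contained in the maximal ideal of $x_1$. So $c_2(X,x)\ge c_2(X_1,x_1)/I\ge1/I$, and we conclude by Corollary \ref{Main3}.
\end{proof}

\subsection{Examples}

\begin{Example}\label{ex-cone}
Let $(X,x)$ be the cone over a polarized manifold $(S,L)$ of dimension $n-1$, where $-K_S\sim_\QQ\iota L$ and $\iota\ge0$. Let $Y$ be the total space of $L^{-1}$. On a suitable cover the twist $\Omega_Y(\log S)(-\frac\iota nS)$ is a vector bundle of logarithmic forms, whose first Chern class is numerically trivial on the exceptional fibre. Taking its direct sum with $\cO$ and $F=S$ we get
$$c_2(X,x)\ge\int_S\Big(c_2(S)-\frac{n-1}{2n}c_1(S)^2\Big)L^{n-3}.$$
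So the local term is at least the Miyaoka--Yau defect of $S$. In particular, by \cite{Ya} it is positive for the log canonical cone over any manifold with $K_S\sim_\QQ0$ that is not an \'etale quotient of an abelian variety.

For a node the above bound is $\frac{n+1}n$. On the quintic threefold with $130$ nodes constructed by D. van Straten \cite{St} we have $\delta_H(X)=50$ and $\varepsilon\ge\frac14$. So the right hand side in Theorem \ref{Main1} is at least $130/3$, and for threefolds it cannot be multiplied by any factor larger than $15/13$.
\end{Example}

\begin{Example}\label{ex-sharp}
Let $M$ be a semistable bundle of rank $r$ on $\PP^{n-1}$ with discriminant $\Delta=2rc_2-(r-1)c_1^2\in\ZZ$. Let $E$ be its pullback under the projection $\PP^n\backslash\{x\}\to\PP^{n-1}$, and let $\theta=0$. Then $E$ is semistable and the left hand side in Theorem \ref{Main5}, (1), equals $\Delta/2r$. On the blow-up of $x$, twist the pullback of $M$ by a rational multiple of the exceptional divisor so that it has degree $0$ on this divisor. This gives a model of value $\Delta/2r$. Since $\varepsilon=1$, equality holds in Theorem \ref{Main5}, (1).
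\end{Example}

\end{document}
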